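# A slab theorem and a Bernstein theorem for translating solitons in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complete embedded translators of finite entropy in $\mathbb R^3$, assuming neither convexity nor containment in a slab. We prove that such a translator of finite genus either lies in a vertical slab or has only paraboloidal ends. This proves Chini's conjecture on simply connected translators of entropy less than three. We then prove that a stable translator of finite entropy is either convex or a *trombone*, a sideways graph formed from a zigzag chain of grim reapers. Finally, we construct trombones with any number of sheets and arbitrary gaps larger than $\pi$, and show that their asymptotic data determine them uniquely.

## 1. Introduction

Write $X=(x,y,z)$. A *translator* is a surface $\Sigma\subset\mathbb R^3$ with $\vec H=e_3^\perp$, so that $\Sigma+te_3$ moves by mean curvature. Unless stated otherwise, translators are smooth, complete, connected and embedded. They are the critical points of the weighted area $\int e^z$, and *stable* refers to this functional. We write $\lambda(\Sigma)$ for the Colding–Minicozzi entropy.

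For an interval $I$ with midpoint $x_I$ and length $w\ge\pi$, put $\gamma=\pi/w$ and $s=s(w)=\sqrt{\gamma^{-2}-1}$. The *grim reapers over $I$* are the translators
$$z=\pm sy-\gamma^{-2}\log\cos\gamma(x-x_I)+\text{const}.$$

### Known results

The mean convex translators are the vertical planes, the grim reapers, the $\Delta$-wings and the bowl. This is due to Wang, Spruck–Xiao and Hoffman–Ilmanen–Martín–White [Wa, SX, HIMW]; see also [BLT]. A key ingredient is Wang's dichotomy: a convex translator is entire or lies in a slab.

Without convexity, Hershkovits [He] showed that a translator with $\lambda\le\sqrt{2\pi/e}$ is a plane or the bowl. For larger entropy the classification results assume a slab.

* Chini [Ch] proved that a simply connected translator in a slab with $\lambda<3$ is mean convex. He conjectured that the slab hypothesis is unnecessary.
* Gama, Martín and Møller developed a structure theory for translators of finite genus and entropy in slabs [GMM1, GMM2], and extended Chini's theorem to finite genus [GMM3]. They also showed that a simply connected translator in a slab with $\lambda=3$ that contains a vertical line is a pitchfork [GMM1].

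Stable translators have one end [IR] and genus zero [KS], so they are simply connected. Chini also conjectured that they are mean convex. This fails, because the pitchforks [HMW1] and prongs [HMW2] of Hoffman, Martín and White are sideways graphs and hence stable. These have entropy $3$ and $4$. To my knowledge they were the only known nonconvex stable examples of finite entropy.

### New results

The first theorem extends Wang's dichotomy to nonconvex translators.

**Theorem A.** *Let $\Sigma$ be a translator of finite genus and finite entropy. Then for some integer $m\ge1$ one of the following holds.*

1. *$\lambda(\Sigma)=m$ and $\Sigma$ lies in a vertical slab. After a rotation about the $z$-axis, $\Sigma-te_3$ converges smoothly as $t\to+\infty$ to planes $x=a_j$ with $a_1\le\dots\le a_m$, and $a_1\le x\le a_m$ on $\Sigma$.*
2. *$\lambda(\Sigma)=m\sqrt{2\pi/e}$, $\Sigma$ has exactly $m$ ends, and $(x^2+y^2)/2z\to1$ at infinity on $\Sigma$. If $m=1$, then $\Sigma$ is the bowl.*

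Since $2\sqrt{2\pi/e}>3$, Theorem A and the results of [Ch] and [GMM3] quoted above give the following.

**Corollary.** *Chini's entropy conjecture holds. More generally, every translator of finite genus with $\lambda<3$ is a vertical plane, a grim reaper, a $\Delta$-wing or the bowl.*

The conjecture itself needs only Theorem A and [Ch].

**Definition.** Let $m\ge3$ and $a_1<\dots<a_m$. Suppose that the intervals $I_j=(a_j,a_{j+1})$ have lengths $w_j\ge\pi$, called the *gaps*. A *trombone* with planes $x=a_j$ is a simply connected translator $\Sigma\subset\{a_1<x<a_m\}$ of finite entropy with the following properties.

* $\Sigma$ is the graph of a smooth function $y=f(x,z)$.
* As $t\to+\infty$, $\Sigma-te_3$ converges smoothly with multiplicity one to the planes $x=a_j$.
* For large $Y$, there are $m-1$ components of $\Sigma\cap\{|y|\ge Y\}$, the *fingers*, lying alternately in $y>0$ and $y<0$. The $j$-th finger has U-shaped cross-sections and joins sheets $j$ and $j+1$. Its translates along its bottom edge converge to a grim reaper over $I_j$ that rises with slope $s(w_j)$ as $|y|$ increases.
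* The rest of $\Sigma\cap\{|y|\ge Y\}$ consists of two graphs over vertical half-planes if $m$ is odd. If $m$ is even, it is one descending U-shaped piece joining sheets $1$ and $m$.

The name comes from the ancient curve shortening flows of Angenent and You [AY], which the high horizontal slices resemble. Choi, Seo, Su and Zhao [CSSZ] classified the embedded ancient curve shortening flows of finite entropy, and the next theorem is an elliptic counterpart of their result.

**Theorem B.** *A translator of finite entropy is stable if and only if it is a vertical plane, a grim reaper, a $\Delta$-wing, the bowl or, after a rotation about the $z$-axis, a trombone. In particular, every stable translator of finite entropy is a graph.*

Theorem B also proves a conjecture in [GMM1]: the plane and the bowl are the only complete translating graphs of finite entropy, in any direction, whose domains are not contained in strips. Indeed, graphs are stable, and every other surface on the list lies in a slab and has at least two sheets. It can therefore be a graph only in a direction parallel to the slab.

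For $w>\pi$, write a grim reaper over $I$ as $y=g_I(x,z)$, where
$$g_I(x,z)=s^{-1}\big(z+\gamma^{-2}\log\cos\gamma(x-x_I)\big).$$
Put $\sigma_j=(-1)^{j+1}$.

**Theorem C.** *Let $m\ge3$, let $a_1<\dots<a_m$ have all gaps larger than $\pi$, and let $b_1,\dots,b_{m-1}\in\mathbb R$. There is exactly one trombone $y=f(x,z)$ with planes $x=a_j$ such that, for each $j$,*
$$f-(\sigma_jg_{I_j}+b_j)\to0\quad\text{as }z\to+\infty,\text{ locally uniformly in }x\in I_j.\tag{1.1}$$
*Its domain is $(a_1,a_m)\times\mathbb R$. Up to the reflection $y\mapsto-y$, every trombone with all gaps larger than $\pi$ is of this form.*

So every integer $m\ge3$ is the entropy of a $(2m-4)$-parameter family of stable translators, modulo isometries. For $m=3$ the parameters are $w_1$ and $w_2$. Pitchforks have $w_1=w_2$, so the vertical line hypothesis in [GMM1] cannot be dropped.

Theorem B includes trombones with a gap equal to $\pi$, such as the prongs. I do not determine the moduli of these borderline trombones.

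## 2. Preliminaries

Let $\nu=(\nu_1,\nu_2,\nu_3)$ be the unit normal, so that $H^2=\nu_3^2$. Put $X'=(x,y)$, $L=e^{-z}\operatorname{div}_\Sigma(e^z\nabla\,\cdot\,)$ and $J=L+|A|^2$. Then
$$Lx=Ly=0,\quad Lz=1,\quad \Delta z=H^2,\quad L(|X'|^2-2z)=2H^2,\quad J\nu_i=0.\tag{2.1}$$
Finite entropy is equivalent to a bound $\operatorname{area}(\Sigma\cap B_r(p))\le Cr^2$, and it implies properness [Ch, Appendix].

Let $\rho_{p,T}(X)=(4\pi T)^{-1}e^{-|X-p-Te_3|^2/4T}$. For $p\in\Sigma$ and $\varphi\ge0$ of polynomial growth, Huisken's monotonicity formula [Hu] gives
$$\varphi(p)\le\int_\Sigma\varphi\,\rho_{p,T}+\int_0^T\!\!\int_\Sigma(L\varphi)_-\,\rho_{p,t}\,dt.\tag{2.2}$$

We use the following standard facts about tangencies of minimal surfaces [HMW3]. Suppose the level sets of $F$ form a foliation by translators, and $\Sigma$ is not a leaf. Then $F|_\Sigma$ has no local extrema. Its critical points are isolated saddles, and they persist under smooth perturbations of the foliation and of the translator.

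Set $\|X\|=\max(|X'|,|z|^{1/2})$ and $Q_r(p)=\{\|X-p\|<r\}$. Until the end of Section 4, $\Sigma$ has finite genus and finite entropy.

**Lemma 2.1.** *$\Sigma$ has finite topology and bounded curvature. If $\|p\|$ is large and $r\le\|p\|/100$, then every Jordan curve in $\Sigma\cap Q_r(p)$ bounds a disc in $\Sigma$.*

*Proof. Ends.* Let $E$ be an unbounded component of the complement of a compact domain in $\Sigma$. Apply (2.2) to a cutoff function that vanishes off $E$ and equals $1$ on $E$ outside a compact set. With $K_0$ the Bessel function,
$$\int_0^\infty\rho_{p,t}(X)\,dt=\frac1{2\pi}e^{(z-z(p))/2}K_0(|X-p|/2)\le C|X-p|^{-1/2}.$$
So for $p$ far out in $E$ we have $\int_E\rho_{p,T}\ge1/2$ for all $T$. Replacing $p$ by $0$ changes this integral by $o(1)$ as $T\to\infty$. Hence there are at most $2\lambda$ ends, and $\Sigma$ is the union of a compact domain $K$ and finitely many annuli.

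*Jordan curves.* Let $d=\|p\|$ be large, so that $K\subset Q_{d/100}(0)$. If the curve bounds no disc, then together with a component of $\partial K$ it bounds a compact annulus $D$.

If $|p'|\ge3d/100$, then $D$ crosses a vertical slab of width $\pi$ that misses $\partial D$. Lowering a grim reaper in this slab until it first touches $D$ contradicts the maximum principle.

Otherwise $|z(p)|=d^2$, and $|X'|\le d/25$ on $D$ by (2.1). Choose $q\in D$ with $z(q)=z(p)/2$. On the flow $D+te_3$, for $-d^2/10\le t\le0$, the function
$$F=|X'|^2+t-\tfrac12(z-z(q))^2$$
satisfies $(\partial_t-\Delta)F=-3H^2\le0$. It is negative at the initial time and on the boundary, yet $F(q,0)\ge0$. This is again a contradiction.

*Curvature.* We argue as in [HMW2]. If $|A|$ were unbounded, blowing up at points $p_n\to\infty$ and scales $\varepsilon_n\to0$ would give a nonflat properly embedded minimal surface with quadratic area growth. A Jordan curve in it is a limit of Jordan curves in $\Sigma\cap B_{C\varepsilon_n}(p_n)$. These bound discs, which lie in $B_{C'\varepsilon_n}(p_n)$ by (2.1) and the maximum principle. So the limit is simply connected. It is then a plane [SS], a contradiction. ∎

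## 3. A sheeting lemma

Given $p_n\in\mathbb R^3$ and $r_n\to\infty$, consider the flows
$$M^n_t=r_n^{-1}(\Sigma-p_n+r_n^2te_3).$$
Height $z$ on $\Sigma-p_n$ corresponds to time $t=-z/r_n^2$. A subsequence converges to an integral Brakke flow that is invariant under vertical translations. The spacetime tracks converge locally in the Hausdorff sense.

Suppose the limit is supported in a plane. By the constancy theorem and Brakke's inequality, it is then that plane with an integer multiplicity $\theta(t)\le\lambda(\Sigma)$, constant in space and nonincreasing in $t$. The next lemma shows that the convergence is smooth as long as $\theta$ does not drop.

**Lemma 3.1.** *Suppose $r_n\le\|p_n\|/100$, and for $|t|<2$ the limit is the plane $x=0$ with constant multiplicity $m\ge1$. Then for large $n$ the part of $\Sigma-p_n$ in $\{|x|,|y|<r_n/2,\ |z|<r_n^2/4\}$ consists of $m$ disjoint graphs $x=u(y,z)$ over the whole rectangle. The rescaled flow of each graph converges smoothly to the plane.*

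*Proof.* Translate $p_n$ to $0$ and write $r=r_n$ and $Q=\Sigma\cap Q_r(0)$. We have $|x|=o(r)$ on $Q$ and $\operatorname{area}Q\le Cr^3$.

Since $(\partial_t-\Delta)x^2=-2|\nabla x|^2$, the tangent planes of $M^n$ converge to $\{x=0\}$ in $L^2_{\rm loc}$ of spacetime. Integrate the identity
$$\frac d{dt}\int\varphi=-\int\varphi H^2-\int\operatorname{div}_{M^n_t}D\varphi$$
in time, for a compactly supported $\varphi\ge0$. As the limiting multiplicity is constant, we get $\iint\varphi H^2\to0$. In the original scale this says
$$\int_QH^2=o(r).\tag{3.1}$$

*Step 1: two good slices.* Choose heights $z^\pm$ with $r^2/2<\pm z^\pm<r^2-1$ and
$$\int_{Q\cap\{|z-z^\pm|<1\}}H^2=o(1/r).$$
Since $J\nu_3=0$ and the curvature is bounded, $(\nu_3^2+|\nabla\nu_3|^2)(q)\le C\int_{\Sigma\cap B_1(q)}H^2$. In particular $H\to0$ on the slices $z=z^\pm$, $|y|\le0.95r$, and these have bounded length in unit balls.

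Where $|H|\le1/2$ we have $|A|\le C(|\nu_3|+|\nabla\nu_3|)$, because $\nabla\nu_3=\pm A(\nabla z)$. So the curvature $\kappa$ of these slices satisfies $\int\kappa^2=o(1/r)$, and arcs of length $O(r)$ turn by $o(1)$. Since $|x|=o(r)$, each slice consists, over $|y|\le0.9r$, of finitely many graphs over the $y$-axis with slope $o(1)$.

To count them, take a cutoff $\eta\ge0$ supported in $(-0.9,0.9)$, and let $\Psi(h)=\int_{Q\cap\{z=h\}}\eta(y/r)|\nabla z|$. We have $\Delta z=H^2$ and $|\nabla y\cdot\nabla z|\le|H|$. The divergence theorem therefore bounds the oscillation of $\Psi$ by
$$C\int_QH^2+\frac Cr\int_Q|H|=o(r).$$
By the coarea formula and convergence of measures, the mean of $\Psi$ is $(m\int\eta+o(1))r$. So each slice has $m$ arcs. Call them $\alpha_1,\dots,\alpha_m$ at height $z^+$ and $\beta_1,\dots,\beta_m$ at height $z^-$, ordered by $x$.

*Step 2: good gradient lines.* From $q\in\bigcup\alpha_j$ with $|y(q)|\le0.85r$, follow the flow of $-\nabla z$, stopping if it reaches $z=z^-$ or $|y|=0.9r$. Let $\mathcal I(q)=\int H^2dt$ along this line. The flow map from the slice has Jacobian $|\nabla z|(q)\exp(-\int_0^tH^2)$. Hence
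$$\int\big(1-e^{-\mathcal I(q)}\big)|\nabla z|\,dq\le\int_QH^2=o(r).$$
Thus $\mathcal I=o(1)$ outside a set of starting points of length $o(r)$. Call the remaining lines *good*. Along a line, $\dot z=-1+H^2$ and $|\dot y|\le|H|$. So a good line runs for time at most $2r^2+1$, changes $y$ by $o(r)$, and ends on some $\beta_k$.

*Step 3: strips.* Suppose two good lines run from the same $\alpha_j$ to the same $\beta_k$, starting at $y_1<y_2$ with $y_2-y_1\ge cr$. Together with arcs of $\alpha_j$ and $\beta_k$ they form a Jordan curve. By Lemma 2.1 it bounds a disc $S\subset\Sigma$, which we call a *strip*.

By the maximum principle, $|x|=o(r)$, $y_1-o(r)\le y\le y_2+o(r)$ and $z\le z^+$ on $S$. If an interior point of $S$ had height $z^-$, then $S$ would contain an arc of some $\beta_i$ reaching $|y|=0.9r$, which is impossible. So the interior of $S$ lies in $z^-<z<z^+$.

The field $\nabla z$ has nonnegative divergence and is tangent to the sides of $S$. Its flux through any slice of $S$ is therefore at most its flux through the top. With (3.1), this gives
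$$\operatorname{area}S\le(1+o(1))(y_2-y_1)(z^+-z^-).$$
By degree, the projection of $S$ covers $[y_1+o(r),y_2-o(r)]\times[z^-,z^+]$. Thus the rescaled flow of $S$ converges with multiplicity one over the interior of the limiting rectangle. By the local regularity theorem [Wh], it converges smoothly there.

*Step 4: the strips match up.* Fix an interval of length $r/10$ in $[-0.85r,0.85r]$. Among $m+1$ almost equally spaced good lines from $\alpha_1$ over this interval, two end on the same $\beta_k$ and bound a strip $S_1$. Repeat with $\alpha_2$ over the middle third of the $y$-range of $S_1$, and so on. We obtain strips $S_j$ from $\alpha_j$ to $\beta_{k(j)}$ whose $y$-ranges share an interval of length $cr$.

These strips have disjoint interiors, since their top arcs are disjoint and gradient lines do not cross. A generic plane $y=\text{const}$ in the common range therefore meets them in $m$ disjoint arcs joining the heights $z^+$ and $z^-$. Such arcs in a planar strip preserve order, so $k(j)=j$.

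Apply this to $[-0.8r,-0.7r]$ and to $[0.7r,0.8r]$. For each $j$ we get a good line from $\alpha_j$ to $\beta_j$ over each interval. The $m$ strips between these pairs converge smoothly by Step 3, and they account for the whole limit measure over $|y|<0.6r$, $|z|<r^2/2$. By the lower density bound, no other part of $\Sigma$ meets the smaller box. ∎

## 4. Proof of Theorem A

Assume $0\in\Sigma$. A limit of the flows $M^n$ with $p_n=0$ is a *blow-down*. For $t<0$ it is self-shrinking, with Gaussian area $\lambda(\Sigma)$.

Ilmanen [Il] proved the following. If embedded surfaces have bounded genus and area ratios, and $\int|\vec H+X^\perp/2|^2\to0$ locally, then their limit is a smooth embedded shrinker with integer multiplicities. Here the shrinker is vertically invariant. The complete embedded shrinking curves are the lines through $0$ and the circle [AL], and any two of them meet. So each blow-down is a vertical plane or the round cylinder, with some multiplicity $m$. The set of blow-downs is connected, so the type and $m$ do not depend on the sequence.

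### The cylindrical case

The blow-down has spacetime support $\{|X'|^2=-2t\}$. Hence $|X'|^2/2z\to1$ at infinity on $\Sigma$.

Given $p_n\in\Sigma$ tending to infinity, let $r_n/\|p_n\|\to0$ sufficiently slowly. Then $M^n$ subconverges to a tangent plane of the cylinder with constant multiplicity $m$. By Lemma 3.1, each high horizontal slice is transverse, and is an embedded $m$-fold cover of a circle under radial projection. So it consists of $m$ closed curves, and $\Sigma$ has $m$ ends. If $m=1$, then $\Sigma$ is the bowl by [He].

### The planar case

Now $\lambda(\Sigma)=m$. Each blow-down is supported in a plane for all times, and by Lemma 3.1 the convergence is smooth for $t<0$.

**Step 1.** *After a rotation, $|x|\le C(1+\|X\|)^{1/10}$ on $\Sigma$.*

For dyadic $r\ge1$, let $\omega(r)$ be the minimum of $\sup_{\Sigma\cap Q_r(0)}\operatorname{dist}(\cdot,P)$ over vertical planes $P\ni0$. Let $P_r$ attain it. Then $\omega(r)=o(r)$, and for large $r$ the angle between $P_r$ and $P_{2r}$ is at most $C\omega(2r)/r$. So it suffices to show that $\omega(r)=O(r^{1/10})$.

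Suppose not. Take $R_n\to\infty$ at which $\omega(r)r^{-1/10}$ exceeds all its earlier values, and let $r_n$ maximize $\omega(r)/r$ over $r\ge R_n$. With $\omega_n=\omega(r_n)$ and dyadic factors $\delta$ and $R$,
$$\omega(\delta r_n)\le\delta^{1/10}\omega_n\quad(r_n^{-1}\le\delta\le1),\qquad \omega(Rr_n)\le R\omega_n\quad(R\ge1).\tag{4.1}$$
Rotate so that $P_{r_n}=\{x=0\}$. Summing the angles gives
$$|x|\le C\omega_nR(1+\log R)\quad\text{on }\Sigma\cap Q_{Rr_n}(0).\tag{4.2}$$

Divide the graph functions of the sheets of $M^n$ by $\omega_n/r_n$. They subconverge to solutions $v_1\le\dots\le v_m$ of $v_t=v_{yy}$ on $t<0$. By (4.2) these grow subquadratically, so they are affine in $y$. Being ordered, they have a common slope: $v_j=\beta y+c_j$. The first inequality of (4.1), evaluated at $y=0$, gives $|c_j|\le C\delta^{1/10}$ for all $\delta$. So $c_j=0$.

Let $\ell_n=x-\beta\omega_ny/r_n$. Then $L|\ell_n|\ge0$. Using (2.2), with (4.2) controlling the tails, we get
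$$|\ell_n(p)|\le\int_\Sigma|\ell_n|\,\rho_{p,2r_n^2}=o(\omega_n)$$
uniformly for $p\in\Sigma\cap Q_{r_n}(0)$. This contradicts the definition of $\omega_n$.

**Step 2.** *For large $Z$, the part of $\Sigma$ over $U=\{z\ge|y|^{3/2}+Z\}$ consists of $m$ graphs $u_1<\dots<u_m$, with*
$$|Du_j|\le Cz^{-7/30},\qquad|A|^2\le Cz^{-16/15}.\tag{4.3}$$

Let $(y_0,z_0)\in U$ and $r=z_0^{3/10}$. Over the region $|y|\le2z_0^{2/3}$, $z_0/2\le z\le2z_0$, Step 1 gives $|x|\le Cz_0^{1/15}=o(r)$. So limits at scale $r$ centered there are supported in $\{x=0\}$, with nonincreasing multiplicity $\theta(t)\le m$.

Call $(y,z)$ *sheeted* if $\Sigma$ consists of $m$ graphs over the rectangle of Lemma 3.1 centered at $(y,z)$. A limit centered at sheeted points has $\theta=m$ near $t=0$, and hence for all $t<0$. So for large $z_0$, Lemma 3.1 gives this implication: if $(y,z)$ is sheeted, then so is $(y',z+2r^2)$ whenever $|y'-y|\le r$.

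The points $(0,z)$ of the region are sheeted, by smooth convergence of the blow-downs. Starting from a suitable one, we reach $(y_0,z_0)$ in at most $|y_0|/r+1$ steps. The total rise is $O(z_0^{29/30})$, so we stay in the region. Finally, interior parabolic estimates at scale $r$ give $|D^iu_j|\le Cz_0^{1/15}r^{-i}$ for $i=1,2$, which is (4.3).

**Step 3: the slab.** Let $\Phi=y^{12}z^{-8}+\Lambda z^{-2}$. On each sheet, (2.1) and (4.3) give
$$J\Phi\le-8y^{12}z^{-9}-2\Lambda z^{-3}+132y^{10}z^{-8}+192|y|^{11}z^{-9}+o(1/z)\Phi.$$
By Young's inequality this is negative if $\Lambda$ and $Z$ are large. Also $\Phi\ge c>0$ on $\partial U$, and $Jz^{-1/10}<0$.

The Jacobi fields $\nu_2,\nu_3$ are $o(z^{-1/10})$. The maximum principle applied to $(\pm\nu_i-C\Phi)z^{1/10}$ therefore gives $|Du_j|\le C\Phi$. Hence $u_j(0,z)$ has a limit $a_j$, and
$$|u_j-a_j|\le C(z^{-1}+|y|\Phi).$$
The right side tends to zero uniformly on the ball $|X-Te_3|\le T^{3/5}$ as $T\to\infty$. Outside that ball, $\rho_{p,T}$ contributes exponentially little. By (2.2), for every $p\in\Sigma$,
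$$(x-a_m)_+(p)\le\lim_{T\to\infty}\int_\Sigma(x-a_m)_+\,\rho_{p,T}=0.$$
Similarly $x\ge a_1$. This proves Theorem A. ∎

## 5. Wings

In this section $\Sigma$ is simply connected, nonplanar, and as in case 1 of Theorem A. The decomposition into wings and the use of exponential barriers on wedges come from [GMM1, GMM2]. We prove the precise statements we need.

From [GMM1] we use one fact: for a translator of finite genus and entropy in a slab, every subsequential limit of $\Sigma+te_3$ as $t\to+\infty$ is a possibly empty union of planes parallel to the slab. By Lemma 2.1 the convergence is smooth. So over any bounded range of $y$, the surface consists of $m$ nearly flat graphs for $z\gg0$, and of some number $k\ge0$ of them for $z\ll0$.

**Lemma 5.1.** *If $|y_n|\to\infty$, every component of a limit of $\Sigma-(0,y_n,z_n)$ is a plane $x=\mathrm{const}$, a grim reaper or a $\Delta$-wing.*

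*Proof.* Let $v\ne\pm e_1$ be a horizontal unit vector and $F=\langle X,v\rangle$. By the maximum principle, a regular level set of $F$ contains no closed curve. So it consists of $(m+k)/2$ proper arcs, which cut $\Sigma$ into discs. Hence $1\le\chi(\{F\le c\})\le m+k$. Over bounded ranges of values, $F$ is a trivial fibration outside a compact set, so each saddle lowers this Euler characteristic. Thus $F$ has finitely many critical points.

Saddles persist. So on a nonplanar component of the limit, $\nu_3$ can vanish only where $\nu=\pm e_1$. Such points are isolated, whereas a Jacobi field has no isolated zeros. Hence $\nu_3\ne0$, and the classification of mean convex translators applies. ∎

Fix a large $Y$. By Lemma 5.1, $y$ has no critical points on $\{|y|\ge Y\}$, and every critical point of $z$ on a slice $y=c$ with $|c|\ge Y$ is a nondegenerate minimum. So each component of $\Sigma\cap\{|y|\ge Y\}$, called a *wing*, is of one of two kinds.

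* A *planar wing* is a graph $x=u(y,z)$ over a half-plane.
* A *U-wing* consists of two graphs over $\{z>h(y)\}$, joined along an *edge* at height $h(y)$. By Lemma 5.1, $h'$ is bounded.

For large $Z$, the part of $\Sigma$ outside $\{|y|\le Y,\ |z|\le Z\}$ consists of the wings, $m$ *top strips* and $k$ *bottom strips*. Each strip is attached to one wing on each side. A U-wing joins two top strips, and a planar wing joins a top strip to a bottom strip. Since $\Sigma$ has one end, these pieces form a **single cycle**.

The function $u_j$ extends through the two adjacent wings to $\{z>h_j(y)\}$. Here $h_j=h$ on a U-wing and $h_j=Z$ on $|y|<Y$, and on a planar wing we set $h_j=-|y|$. Call this graph *sheet $j$*, and put $d=z-h_j(y)$ on it.

**Lemma 5.2.** *There is $\kappa>0$ such that, on sheet $j$,*
$$|x-a_j|+|\nu_2|+|\nu_3|\le Ce^{-\kappa d}.\tag{5.1}$$
*A U-wing joining sheets $i<j$ has width $w=a_j-a_i\ge\pi$. As $|y|\to\infty$, $dh/d|y|$ tends to $s(w)$ or to $-s(w)$, and the translates of the wing along its edge converge to the corresponding grim reaper over $(a_i,a_j)$.*

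*Proof.* By Theorem A and Lemma 5.1, $|Du_j|+|D^2u_j|\to0$ as $d\to\infty$. The graph equation is $a^{kl}(Du)u_{kl}+u_z=0$, with $a^{kl}=\delta_{kl}-u_ku_l/(1+|Du|^2)$. So each directional derivative $q$ of $u_j$ solves an equation
$$a^{kl}q_{kl}+q_z+b^kq_k=0,\qquad a^{kl}\to\delta_{kl},\quad b^k\to0\quad\text{as }d\to\infty.\tag{5.2}$$

Fix $\Lambda>\sup|h_j'|$, and a point $(y_0,z_0)$ where $d=d_0$ is large. On the wedge $z>z_0-d_0/2+\Lambda|y-y_0|$ we have $d\ge d_0/2-C$, and $q\to0$ at infinity. For small $\kappa$, the function
$$\sum_\pm\exp\big(-2\kappa(z-z_0+d_0/2\pm\Lambda(y-y_0))\big)$$
is a supersolution there and is at least $1$ on the boundary. Hence $|Du_j|\le Ce^{-\kappa d}$ for large $d$. Integrating upwards gives (5.1).

By (5.1) and Lemma 5.1, every limit along the edge is a grim reaper or a $\Delta$-wing over exactly $(a_i,a_j)$. So $w\ge\pi$. The edge of a $\Delta$-wing has positive second derivative, and its slope fills the open interval $(-s,s)$ [HIMW]. Hence for each $\eta>0$ and large $|y|$, we have $|h'|\le s+\eta$, and $h''\ge c(\eta)>0$ wherever $|h'|\le s-\eta$. This forces $h'$ to converge to $s$ or $-s$. ∎

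Call a U-wing *descending* if $dh/d|y|\to-s(w)<0$.

## 6. Proof of Theorem B

Each surface on the list has a nowhere vanishing Jacobi field, so it is stable. Conversely, let $\Sigma$ be stable with finite entropy. It is simply connected [IR, KS], so by Theorem A it is the bowl or lies in a slab. In the slab case with $m\le2$ it is mean convex by [Ch]. Assume from now on that $m\ge3$.

A *cut* is a bottom strip or a descending wing.

**Step 1: there is at most one cut.** We adapt the harmonic function argument of Schoen and Yau [SY], used for ends of translators in [IR].

Each cut contains a ray along which $z$ decreases linearly. If there are two cuts, join their rays to form a proper arc $\Gamma$. Its unit neighborhood has finite weighted area. By the cycle structure, each side of $\Gamma$ contains a top strip up to a compact set, and so has infinite weighted area.

Let $\psi_0$ be a Lipschitz function that equals $0$ on one side and $1$ on the other, outside that neighborhood. From $Lz=1$ and $|\nabla z|\le1$ we get
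$$\int\varphi^2e^z\le4\int|\nabla\varphi|^2e^z\qquad(\varphi\in C_c^\infty(\Sigma)).$$
Minimizing the weighted Dirichlet energy therefore gives $\psi$ of finite energy with $L\psi=0$ and $\psi-\psi_0\in L^2(e^z)$. In particular $\psi$ is not constant.

Bochner's formula reads $\frac12L|\nabla\psi|^2=|\nabla^2\psi|^2-|A(\nabla\psi)|^2$. Testing stability with $\eta|\nabla\psi|$ gives
$$\int\eta^2\big(|A|^2|\nabla\psi|^2-|A(\nabla\psi)|^2\big)e^z\le\int|\nabla\eta|^2|\nabla\psi|^2e^z.$$
For standard cutoffs $\eta$ the right side tends to zero. So $\det A=0$ wherever $\nabla\psi\ne0$, and hence everywhere by analyticity. A complete flat surface is a cylinder over a curve, so $\Sigma$ is a plane or a grim reaper. This contradicts $m\ge3$.

**Step 2: the wings form a zigzag.** Remove the cut from the cycle, if there is one, together with any adjacent planar wings. What remains is a path or cycle through all $m$ top strips, joined by nondescending U-wings.

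Consider such a wing, joining sheets $i<j$. By embeddedness, the sheets between $i$ and $j$ are paired on that side by U-wings lying inside it, with higher edges. None of these can be narrower. Otherwise its asymptotic slope would be smaller than that of the outer wing, and its edge would eventually be lower.

So every index in $[i,j]$ has value $a_i$ or $a_j$, and the two values occur equally often. If $p$ is the last index with $a_p=a_i$, then $p+1$ is the first with $a_{p+1}=a_j$, and $i+j=2p+1$. Thus $i$ determines $j$, and $j$ determines $i$.

It follows that if the path reversed direction at some sheet, both of its wings would lead to the same sheet. The cycle would then close with $m=2$. So the path is monotone. It visits $1,2,\dots,m$ in order, and there is exactly one cut.

The $m-1$ wings on the path are the fingers. They alternate sides, and $a_{j+1}-a_j\ge\pi$. The remaining wings of sheets $1$ and $m$ lie on opposite sides if $m$ is odd, and on the same side if $m$ is even. So they are two planar wings in the first case and one descending wing in the second. We call them the *closing wings*.

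**Step 3: $\nu_2$ never vanishes.** This is a two-piece argument in the spirit of [Ro, Br, Ch], with grim reapers in place of planes.

Suppose $\nu_2$ has a zero. Its zeros are not isolated, so there is one, $p$, at which $\nu_3\ne0$. For suitable $b$, the point $p$ is then a critical point on $\Sigma$ of
$$F=z+\log\sin(x-b),\qquad x\in I=(b,b+\pi).$$
The level sets of $F$ are grim reapers, so $p$ is a saddle. After perturbing $b$ and $p$, we may assume that no $a_j$ lies in $\partial I$. Let $\Omega=\Sigma\cap\{F>F(p)\}$, and note that $z$ is bounded below on $\Omega$.

Distinct sectors of $\Omega$ at $p$ lie in distinct components. Otherwise a Jordan curve in $\Omega\cup\{p\}$ would bound a disc containing a sector where $F<F(p)$. By the maximum principle this disc lies in $\{x\in I\}$, so $F$ would have an interior minimum. Also, every component of $\Omega$ is unbounded, since $F$ has no local maximum.

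So $\Omega$ has at least two unbounded components. We get a contradiction by showing that all its distant points lie in one component. As the gaps are at least $\pi$, there are two cases.

*Case 1: $\bar I\subset I_j$ for some $j$.* Then $w_j>\pi$. By Lemma 5.2, all distant points of $\Omega$ lie on finger $j$. Far out, the part of this finger with $x\in\bar I$ is a vertical graph with $\partial z/\partial|y|\ge s(w_j)/2>0$. Moving outwards at fixed $x$ therefore increases $F$ to infinity, and this connects any two distant points within $\Omega$.

*Case 2: $I$ contains exactly one $a_j$.* By Lemma 5.2, distant points of $\Omega$ lie on a finger adjacent to sheet $j$, or on sheet $j$ where $d$ is large. In the latter region $F$ increases upwards along the slices $y=\text{const}$, by (5.1).

The slices of finger $j$ converge to the curve $z=-\gamma^{-2}\log\sin\gamma(x-a_j)+\text{const}$, where $\gamma=\pi/w_j\le1$. For $0<\theta<\pi$ we have $\gamma^{-1}\cot\gamma\theta\ge\cot\theta$. This is clear if $\gamma\theta\le\pi/2$, and follows from the convexity of $\tan$ on $[0,\pi/2)$ otherwise. So along that curve, for $a_j<x<b+\pi$,
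$$\frac{dF}{dx}\le\cot(x-b)-\cot(x-a_j)<0.$$
The derivative of $e^F$ is also nonzero at $x=b+\pi$. Hence the monotonicity holds on the distant slices of the finger as well. Finger $j-1$ is symmetric.

Thus every distant point of $\Omega$ can be moved within $\Omega$, along its slice, arbitrarily high up sheet $j$. Any two of them can then be joined there. This completes Step 3.

The surface $\Sigma$ separates $\mathbb R^3$ and $\nu_2$ has a fixed sign. So each line parallel to $e_2$ meets $\Sigma$ at most once, and $\Sigma$ is a graph $y=f(x,z)$. It is therefore a trombone. ∎

## 7. Theorem C: asymptotics and uniqueness

Let $\Sigma$ be a trombone with all gaps larger than $\pi$. Reflect it so that finger $j$ lies in $\sigma_jy>0$, and orient it so that $\nu_2>0$.

A boundary point of the domain of $f$ is a limit of projections of points with $z$ bounded and $|y|\to\infty$. These lie on closing wings, so $x\to a_1$ or $x\to a_m$ by (5.1). Hence the domain is $(a_1,a_m)\times\mathbb R$. The translator equation for $f$ is
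$$\operatorname{div}(e^zDf/W)=0,\qquad W=\sqrt{1+|Df|^2}.\tag{7.1}$$

**Lemma 7.1.** *There are constants $b_j$ and $\mu>0$ such that $f-(\sigma_jg_{I_j}+b_j)\to0$ as $z\to\infty$, uniformly on $\{x\in I_j:\operatorname{dist}(x,\partial I_j)\ge e^{-\mu z}\}$.*

*Proof.* Consider a finger with $\sigma_j=1$. Write $\gamma=\cos\zeta$ and $S=\sin\zeta$, so that $s=S/\gamma$. Put
$$\tau=\gamma y+Sz,\qquad\phi=\gamma\nu_2+S\nu_3,\qquad E=e^{-\gamma^2d}.$$
On the limiting grim reaper, $\tau$ is arclength along the rulings, $\phi=0$, $JE=0$, $\nabla E\perp\nabla\tau$ and $|A|^2=\gamma^2E^2$.

Fix $0<\alpha<\min(S,\kappa)/2$. Put $\eta=\alpha(S-\alpha)/2$ and $v=e^{-\alpha\tau}(E+\eta)$. On the grim reaper,
$$Jv=e^{-\alpha\tau}\big(\eta\gamma^2E^2-2\eta(E+\eta)\big)\le-\eta v.$$
The same inequality holds on the planar limits that arise when $d\to\infty$. By compactness, $Jv<0$ on the part $y\ge Y_1$ of the finger, for some $Y_1$.

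Fix $R$ so that $e^{-2\alpha\tau}$ is a supersolution of (5.2) on $d\ge R$. For $\varepsilon>0$, let $\phi_\varepsilon=\pm\phi-\varepsilon\nu_2$. By convergence to the grim reaper, $\phi_\varepsilon<0$ on $\{d\le R,\ y\ge Y_\varepsilon\}$ for some $Y_\varepsilon$.

On either sheet over $\{d\ge R,\ y\ge Y_\varepsilon\}$, the function $\sqrt{1+|Du|^2}\,\phi_\varepsilon$ is a directional derivative of $u$. It has nonpositive upper limit at infinity, and it is $O(e^{-\kappa z})$ on $y=Y_\varepsilon$. So (5.2) gives $\phi_\varepsilon\le C_\varepsilon e^{-2\alpha\tau}$.

Thus $(\phi_\varepsilon)_+/v\to0$ at infinity. Since $J\phi_\varepsilon=0>Jv$, this ratio has no positive interior maximum. It is therefore at most $\sup_{y=Y_1}|\phi|/v$, which is finite by (5.1) and independent of $\varepsilon$. Letting $\varepsilon\to0$ gives
$$|\phi|\le Ce^{-\alpha\tau}\le Ce^{-\alpha Sz}.$$

Harnack's inequality gives $\nu_2\ge ce^{-Cd}$ on the finger. By (5.1), it follows that $\nu_2\ge c\operatorname{dist}(x,\partial I_j)^N$ for some $N$. At height $z$, the finger covers all $x\in I_j$ at distance at least $Ce^{-\kappa z}$ from $\partial I_j$. So for small $\mu$ and large $z$, on the set in the statement,
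$$|f_z-1/s|=\frac{|\phi|}{S\nu_2}\le Ce^{-\alpha Sz/2}.$$
Integrating upwards, $f-z/s$ converges uniformly there to a function of $x$. By Lemma 5.2, this function is the grim reaper profile plus a constant. ∎

Let $\mathcal N=\{(x,z):\operatorname{dist}(x,\{a_1,\dots,a_m\})\le e^{-\mu z}\}$. At the points of finger $j$ with $\operatorname{dist}(x,\partial I_j)=e^{-\mu z}$, the lemma gives $d=(\mu\gamma^{-2}+o(1))z$. Along a horizontal slice of a finger, $d$ increases away from the tip, and off the fingers $d\ge z-C$. So there is $c_0>0$ such that, for large $z$,
$$d\ge c_0z\quad\text{and}\quad|\nu_3|\le Ce^{-c_0z}\qquad\text{over }\mathcal N.\tag{7.2}$$

**Proof of uniqueness.** Let $f$ and $\tilde f-\varepsilon$ be trombones with the same data, where $\varepsilon>0$. By symmetry it suffices to show $f\le\tilde f$. Put $\chi=\min((f-\tilde f)_+,1)$. By Lemma 7.1, $\chi$ vanishes outside $\mathcal N$ for large $z$.

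Fix $0<\eta<\min(c_0,1)$. On sheet $j$, let $q_j=\operatorname{sign}(\partial_yu_j)(\tilde u_j-u_j)$. Consider it on the region where $z\ge Z_1$ and $d\ge R$ for both surfaces, choosing first $R$ and then $Z_1$ large. There it solves an equation of the form (5.2), for which $e^{-(1-\eta)z}$ is a supersolution.

At bounded $d$ the two fingers converge to distinct parallel grim reapers, ordered so that $q_j<0$. Hence $q_j\le0$ on the lateral boundary of the region. With (5.1), we also get $\limsup q_j\le0$ at infinity. Since $q_j$ is bounded on $z=Z_1$, the maximum principle gives
$$q_j\le Ce^{-(1-\eta)z}.$$

Now fix a large height $T$. By (7.2), the planar set $\{\tilde f(x,T)<y<f(x,T)\}$ lies between the graphs of $u_j$ and $\tilde u_j$, over points of these regions where $q_j>0$. So its part in $|y|\le T^2$ has area at most $CT^2e^{-(1-\eta)T}$. By (5.1), those $x$ with $|f|>T^2$ or $|\tilde f|>T^2$ lie within $Ce^{-cT^2}$ of $a_1$ or $a_m$. Therefore
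$$\int\chi(x,T)\,dx\le CT^2e^{-(1-\eta)T}.\tag{7.3}$$

We finish with the classical flux argument for minimal graphs (cf. [CK]). The field $V=e^z(Df/W-D\tilde f/\tilde W)$ is divergence free, and $|V|\le2e^z$. It tends to zero as $x\to a_1$ or $x\to a_m$ with $z$ fixed. Moreover $D\chi\cdot V\ge0$, with equality only where $D\chi=0$. By (7.2) and (7.3),
$$\int_{z<T}D\chi\cdot V=\int_{z=T}\chi\,V\cdot e_3\,dx\le CT^2e^{(\eta-c_0)T}\longrightarrow0.$$
So $\chi$ is constant, and hence zero. ∎

## 8. Theorem C: existence

Add the intervals $I_0=(a_1-4,a_1)$ and $I_m=(a_m,a_m+4)$, with $b_0=b_m=0$. Put $g_j=\sigma_jg_{I_j}+b_j$ for $0\le j\le m$.

### Approximate solutions

For large dyadic $T$, choose a smooth function $\varphi_T$ on $\mathbb R$ as follows. It equals $\sigma_0T^2$ for $x\le a_1$ and $\sigma_mT^2$ for $x\ge a_m$. On $I_j$, for $1\le j<m$, it satisfies
$$0\le\sigma_j\varphi_T-\max\big(\sigma_jg_j(\cdot,T),\ell\big)\le1/T.$$
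Here $\ell=-T^2$ on the outer halves of $I_1$ and $I_{m-1}$, and $\ell=0$ elsewhere.

Equation (7.1) is the equation of minimal Killing graphs in the metric $e^z\delta_{ij}$. It is solvable on small discs and has an interior gradient estimate [DHL, DLR], so Perron's method applies. Constants are solutions. For $\Lambda\ge\sup|\varphi_T''|$, the functions $\varphi_T(x)\pm\Lambda(T-z)$ are respectively a supersolution and a subsolution. So there is a bounded solution $f_T$ on the half-plane $z<T$ with boundary values $\varphi_T$.

We claim that
$$\sigma_jf_T\ge\sigma_jg_j\quad\text{on }I_j\times(-\infty,T],\qquad0\le j\le m.\tag{8.1}$$
For $\varepsilon>0$, the closure of $\{\sigma_j(g_j-f_T)>\varepsilon\}$ avoids the top and sides of this half-strip. In the flux argument of Section 7, the only boundary term is then at the bottom, and it is $O(e^z)$ as $z\to-\infty$. This proves (8.1).

For $j=0,m$, the same argument applies to $g_j+\sigma_j(T^2-CT)$. Hence
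$$\sigma_jf_T\to+\infty\quad\text{locally uniformly on }I_j\times\mathbb R,\qquad j=0,m.\tag{8.2}$$

### An outer barrier

We now bound each finger from the other side. Fix $1\le j<m$. By symmetry assume $\sigma_j=1$.

For large $t$, let $I^t$ be $I_j$ enlarged by $2t^{-2}$ at each end, and let $K^t$ be $\bar I_j$ enlarged by $t^{-2}$ at each end. Write $g^t=g_{I^t}$. The function $-(\gamma^2s)^{-1}\log\cos\gamma(x-x_I)$ increases with $\gamma$. So for $0\le z\le2t$,
$$g_{I_j}\le g^t+C/t\ \text{ on }I_j,\qquad g^t\le g^{t/2}+C/t\ \text{ on }I^t.\tag{8.3}$$

Let $|\beta-b_j|\le1$ and $t/4\le z\le2t\le T$. By (8.1) for the two neighboring intervals,
$$f_T\le-ct+C\log t<0\quad\text{for }x\in K^{t/2}\setminus\operatorname{int}K^t.\tag{8.4}$$
On the other hand, $g^t+\beta\ge ct-C\log t>0$ for $x\in K^t$.

**Lemma 8.1.** *There is $t_0$, independent of $T$, with the following property. Let $t_0\le t\le T/2$ and $|\beta-b_j|\le1$. If $f_T\le g^t+\beta$ on $K^t\times\{2t\}$, then $f_T\le g^t+\beta+1/t$ on $K^t\times[t,2t]$.*

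*Proof.* We bend the grim reaper along a convex curve. Let $\gamma=\cos\zeta$ and $s=\tan\zeta$ be the constants of $I^t$, and set
$$P(x)=-\gamma^{-1}\log\cos\gamma(x-x_{I_j}).$$
Then $P''=\gamma(1+P'^2)$, and $0\le P\le C\log t$ on $K^t$.

Define a unit speed curve $\Gamma$ in the $(y,z)$-plane, with normal $N$, by
$$\Gamma'=(-\cos\theta,-\sin\theta),\quad N=(-\sin\theta,\cos\theta),\quad\theta'=\gamma-\cos\theta,\quad\zeta<\theta\le\pi.$$
As $\theta\downarrow\zeta$, it approaches a line of slope $s$ exponentially fast. Translate $\Gamma$ so that this line is $y=z/s+\beta$ and the endpoint $\theta=\pi$ has height $t/2$.

The surface $\{(x,\Gamma+P(x)N):x\in K^t\}$ is a graph $y=\bar f(x,z)$ over $\{z\ge t/2-P(x)\}$, with $\bar f_z=\cot\theta$. Replacing $\Gamma$ by its asymptote would give the graph of $g^t+\beta$. By convexity and the exponential approach,
$$\bar f\ge g^t+\beta\ \text{ everywhere},\qquad\bar f\le g^t+\beta+Ce^{-ct}\ \text{ for }z\ge t.$$

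The unit normal pointing into $\{y<\bar f\}$ is $n=(-P',N)/\sqrt{1+P'^2}$. The parallel curve $\Gamma+PN$ has curvature $\theta'/(1+P\theta')$. Hence
$$\sqrt{1+P'^2}\;\langle\vec H-e_3,n\rangle=\gamma-\frac{\theta'}{1+P\theta'}-\cos\theta\ge0.$$
This says that $\bar f$ is a supersolution of (7.1).

Consider $f_T-\bar f$ on the compact set $\{x\in K^t,\ t/2-P(x)\le z\le2t\}$. It is nonpositive on the top by hypothesis, and on the sides by (8.4). It has no maximum on the bottom, where $\bar f_z=-\infty$. By the maximum principle $f_T\le\bar f$, and the lemma follows. ∎

By (8.3) and the choice of $\varphi_T$, the hypothesis of the lemma holds for $t=T/2$ and $\beta=b_j+C/T$. By (8.3) and (8.4), the conclusion for $(t,\beta)$ implies the hypothesis for $(t/2,\beta+C/t)$. The errors form a geometric series, so $|\beta-b_j|\le1$ throughout if $t_0$ is large. Thus for all dyadic $t$ with $t_0\le t\le T/2$,
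$$f_T\le g^t+b_j+C/t\quad\text{on }K^t\times[t,2t].\tag{8.5}$$

### Passing to the limit

The enlarged intervals of adjacent fingers overlap. So (8.1), (8.5) and its mirror image for $\sigma_j=-1$ bound $f_T$ locally uniformly on $(a_1,a_m)\times(2t_0,\infty)$. A subsequence converges there to a solution $f$, which satisfies (1.1).

The graphs of the $f_T$ are calibrated for the weighted area. Away from $z=T$, they therefore have uniformly bounded area in unit balls and, by stability, uniformly bounded curvature. A further subsequence converges smoothly to a properly embedded, possibly disconnected translator. Let $\Sigma$ be the component containing the graph of $f$.

By (8.2) and the strong maximum principle, $\Sigma$ lies in $a_1<x<a_m$. So it has quadratic area growth and finite entropy. The Jacobi field $\nu_2$ is nonnegative and not identically zero, hence positive. Thus $\Sigma$ is stable and is a graph in the $y$-direction, and it equals the graph of $f$ above height $2t_0$.

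As $z\to\infty$, we have $f\to\sigma_j\infty$ locally uniformly on $I_j$. At fixed large $z$, properness and (8.5) give $f\to\sigma_0\infty$ as $x\to a_1$ and $f\to\sigma_m\infty$ as $x\to a_m$. So the limit planes of $\Sigma-te_3$ are exactly $x=a_1,\dots,x=a_m$. There are at least three of them, so by Theorem B, $\Sigma$ is a trombone with the prescribed data. This proves Theorem C. ∎
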